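\documentclass[11pt]{amsart}
\usepackage{hyperref,amsfonts,amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\res}{\mathbin{\llcorner}}

\title[Stationary integral cycles and non-minimizing pairs of planes]
{Stationary integral cycles asymptotic to\\ a non-minimizing pair of oriented $n$-planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

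\begin{document}

\begin{abstract}
For $n\ge3$ and in any codimension, we prove a sharp lower bound for the renormalized mass of a connected stationary integral $n$-cycle asymptotic to two disjoint $n$-planes. The bound depends only on the distance between the planes and on the amount by which they violate the angle criterion. Equality characterizes a family of $SO(n)$-invariant necks that joins the catenoid to the Lagrangian catenoid. In codimension two, we determine the unique neck of least renormalized mass for every disjoint non-minimizing pair.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Schoen}, Schoen proved that a complete connected minimal hypersurface in $\R^{n+1}$ with two ends, regular at infinity, is a catenoid. For $n\ge3$ its ends approach two parallel planes. In higher codimension the two planes may be tilted against each other, and the reflection method behind Schoen's theorem is no longer available.

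Consider two oriented affine $n$-planes $P$ and $Q$ in $\R^N$. After enlarging $N$, there are orthonormal vectors $e_1,\dots,e_{2n}$ in which their orienting $n$-vectors are
\[
\vec P=e_1\wedge\cdots\wedge e_n,\qquad
\vec Q=\bigwedge_{j=1}^n(\cos\theta_j\,e_j+\sin\theta_j\,e_{n+j}),
\]
with characterizing angles $0\le\theta_1\le\cdots\le\theta_{n-1}\le\theta_n\le\pi-\theta_{n-1}$. We set
\begin{equation}\label{eq:psi}
\varphi_j=\theta_j\quad(j<n),\qquad \varphi_n=\pi-\theta_n,\qquad
\psi=\varphi_1+\cdots+\varphi_n .
\end{equation}
By the angle criterion of Nance and Lawlor \cite{Nance,Lawlor}, the tangent cone of $P+Q$ at infinity is area-minimizing exactly when $\psi\ge\pi$. We call the pair \emph{non-minimizing} if $\psi<\pi$.

The borderline case $\psi=\pi$ is now understood for transverse planes in $\R^{2n}$. Imagi, Joyce and Oliveira dos Santos \cite{IJO} showed that the Lawlor necks are the only smooth exact special Lagrangians with these ends. J.~Lee \cite{Lee} proved that every stationary integral cycle with these ends is calibrated, and classified such cycles when all $\varphi_j=\pi/n$. Li and Wang \cite{LiWang} completed the classification for all angles with $\psi=\pi$. These results depend on a calibration of the limiting cone, as does the related rigidity theorem of Edelen, Franco Reyna and Minter \cite{EFM}.

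The catenoid sits at the other extreme, $\psi=0$. In the whole range $0<\psi<\pi$ there is neither a reflection method nor a calibration. This leads to the following question:

\textit{Among the connected stationary integral cycles asymptotic to a non-minimizing pair of planes, is there a distinguished one, and what characterizes it?}

Let $n\ge3$ and suppose that $d=\operatorname{dist}(P,Q)>0$. A \emph{neck} between $P$ and $Q$ is a stationary integral $n$-cycle $T\neq P+Q$ that is regular at infinity and asymptotic to $P+Q$ (Definition \ref{def:asymptotic}). Nothing is assumed about its topology, singularities, stability or symmetry. Let $T_R$ be obtained by cutting off both ends at radius $R$, and let $\omega_n$ be the volume of the unit $n$-ball. The \emph{renormalized mass} of $T$ is
\[
\m(T)=\lim_{R\to\infty}\bigl(\M(T_R)-2\omega_nR^n\bigr).
\]

The model necks are explicit. For $0\le c<1$, put
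\[
W(s)=\sqrt{(1+s)^n-1-(1-c^2)s},\quad
\alpha(s)=\int_0^s\frac{c\,ds}{2(1+s)W},\quad
\beta(s)=\int_0^s\frac{\sqrt{1-c^2}\,ds}{2W},
\]
and consider
\begin{equation}\label{eq:twisted}
\bigl\{\bigl(\sqrt{1+s}\;e^{\pm i\alpha(s)}x,\ \pm\beta(s)\bigr): s\ge0,\ x\in S^{n-1}\bigr\}\subset\C^n\times\R ,
\end{equation}
where the two signs agree. This is a smooth $SO(n)$-invariant minimal submanifold. It is the catenoid for $c=0$, and it tends to the Lagrangian catenoid as $c\to1$. Its ends have $\varphi_1=\cdots=\varphi_n=\psi/n$, where $\psi=2n\alpha(\infty)$ increases from $0$ to $\pi$ with $c$. We write $C_{\psi,d}$ for the rescaled copy whose asymptotic planes are at distance $d$. Its renormalized mass is $\mu_n(\psi)d^n$, where
\begin{equation}\label{eq:mu}
\mu_n(\psi)=\omega_n\,(1-c^2)^{1-\frac n2}\Bigl(\int_0^\infty\frac{ds}{W(s)}\Bigr)^{1-n}.
\end{equation}

\subsection{Main results}

The first theorem is a sharp inequality, valid for all non-minimizing pairs and in every codimension.

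\begin{theorem}\label{main1}
For $n\ge3$, let $P$ and $Q$ be oriented affine $n$-planes in $\R^N$ at distance $d>0$, with $\psi<\pi$. Then every neck $T$ between $P$ and $Q$ satisfies
\[
\m(T)\ge\mu_n(\psi)\,d^n .
\]
Equality holds if and only if $T$ is congruent to $C_{\psi,d}$.
\end{theorem}

We will see that $n\,\m(T)=Fd$, where $F$ is the flux of $T$ in the direction from $P$ to $Q$. So Theorem \ref{main1} is also a sharp bound for the height of a neck in terms of its flux, $F\ge n\mu_n(\psi)d^{n-1}$.

When the angles $\varphi_j$ are equal, Theorem \ref{main1} identifies the unique neck of least renormalized mass. The second theorem does the same for all pairs in codimension two. Here the model is an $SO(n-1)$-invariant neck $E_{\psi,d}\subset\R^{n+2}$ foliated by ellipsoids, described in Section \ref{sec:necks}.

\begin{theorem}\label{main2}
For $n\ge3$, let $P$ and $Q$ be oriented affine $n$-planes in $\R^{n+2}$ at distance $d>0$, with $\psi<\pi$. Then a congruent copy of $E_{\psi,d}$ is a neck between $P$ and $Q$, and every neck $T$ between them satisfies
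\[
\m(T)\ge\m(E_{\psi,d}).
\]
Equality holds if and only if $T$ is congruent to $E_{\psi,d}$.
\end{theorem}

The hypothesis $\psi<\pi$ loses nothing, by Remark \ref{rem:minimizing}. The two theorems do fall short of a full analogue of Schoen's theorem, since we do not exclude necks of larger mass. We also leave open the case $d=0$, and the exact minimum for a prescribed pair with unequal angles in codimension greater than two.

The proof is a complex version of Schwarz symmetrization. We slice $T$ by hyperplanes parallel to both planes. To each slice we attach one complex number, the integral of the holomorphic volume form over a filling. This turns $T$ into a plane curve that must turn through the angle $\psi$. Almgren's optimal isoperimetric inequality \cite{Almgren} bounds the mass of $T$ from below by a weighted length of this curve. Because the pair is non-minimizing, this bound alone is not enough. Stationarity supplies a free scaling parameter, which we use to match the waist of $T$ with that of the model.

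Our treatment of the ends follows \cite{Lee}. The models come from Lawlor's ansatz of evolving quadrics \cite{Lawlor,Joyce} with one extra coordinate, and we claim no novelty for the examples themselves. For $n=2$ such surfaces are due to Hoffman and Osserman \cite{HO}; see also \cite{HLee}. A variational characterization of the catenoid among minimal annuli in $\R^3$ was given by Bernstein and Breiner \cite{BB}. Height estimates of a different kind belong to the theory of minimal tubes; see \cite{Tkachev} and the references there.

\section{Preliminaries}

Throughout, $n\ge3$ and $\gamma=(n-1)/n$.

\subsection{Integral currents}
We use the notation of \cite{Federer,Simon}. Thus $\|T\|$ is the mass measure of $T$, $\vec T$ is its orienting $n$-vector, and $\M(T)$ is its mass. An integral cycle is a locally integral current without boundary. It is stationary if its associated varifold is stationary. We need the following theorem.

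\begin{theorem}[Almgren \cite{Almgren}]\label{thm:almgren}
Let $\Sigma\ne0$ be a compactly supported integral $(n-1)$-cycle in a Euclidean space of any dimension, and let $D$ be an integral current of least mass with $\partial D=\Sigma$. Then
\[
\M(\Sigma)\ge n\omega_n\bigl(\M(D)/\omega_n\bigr)^{\gamma}.
\]
Equality holds only if $D$ is a flat round $n$-disk of multiplicity one.
\end{theorem}

\subsection{Calibrations}
We call a constant complex-valued $n$-form $\Phi$ on a Euclidean space $V$ a \emph{complex calibration} if $|\Phi(\xi)|\le1$ for every unit simple $n$-vector $\xi$. For a compactly supported integral $(n-1)$-cycle $\Sigma$ in $V$, define
\[
Z(\Sigma)=D(\Phi)/\omega_n\in\C ,
\]
where $D$ is any compactly supported current with $\partial D=\Sigma$. This number does not depend on $D$, and it is unchanged when $\Sigma$ is translated.

Let $p\in\C$ with $|p|\le1$. For a unit simple $(n-1)$-vector $\tau$, let $\Phi_p(\tau)\in V$ be the vector defined by
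\[
\langle\Phi_p(\tau),v\rangle=\re\bigl(\bar p\,\Phi(v\wedge\tau)\bigr),\qquad v\in V .
\]
Then $|\Phi_p(\tau)|\le|p|$, and we set
\[
N_p(\Sigma)=\int\sqrt{1-|\Phi_p(\vec\Sigma)|^2}\;d\|\Sigma\| .
\]

We will use two complex calibrations, one for each main theorem. Each comes with a group $\mathcal G$ of isometries and a function $H$.

\smallskip
\noindent\textbf{Case I.} Here $V=\C^n\times\R^l$, $\Phi=dz^1\wedge\cdots\wedge dz^n$, $\mathcal G=U(n)$, and
\[
H(Z,p)=(1-|p|^2)^{\frac12}\,|Z|^{\gamma}.
\]
By \cite{HL}, $\Phi$ is a complex calibration, and $|\Phi(\xi)|=1$ exactly for the Lagrangian planes of $\C^n$.

\smallskip
\noindent\textbf{Case II.} Here $V=\R^{n-1}\times\C\subset\C^n$, $\Phi=dx^1\wedge\cdots\wedge dx^{n-1}\wedge dz^n$, $\mathcal G=U(1)$ acts on the last factor, and
\[
H(Z,p)=(1-|p|^2)^{\frac1{2n}}\bigl(|Z|^2-(\re\bar pZ)^2\bigr)^{\frac\gamma2}.
\]
Each form $\re(e^{-i\theta}\Phi)$ is simple and of unit length. So $\Phi$ is a complex calibration, and $|\Phi(\xi)|=1$ exactly for the planes $\R^{n-1}\times e^{i\theta}\R$.

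\smallskip
In both cases $U^*\Phi=(\det U)\Phi$ for $U\in\mathcal G$. Hence
\begin{equation}\label{eq:equivariance}
\Phi_{(\det U)p}(U\tau)=U\,\Phi_p(\tau).
\end{equation}

\begin{lemma}\label{lem:iso}
In Cases I and II, if $|p|<1$, then
\begin{equation}\label{eq:iso}
N_p(\Sigma)\ge n\omega_nH(Z(\Sigma),p).
\end{equation}
Suppose that $(\Sigma,p)$ and $(\Sigma',p')$ both give equality, and that $Z(\Sigma')=\epsilon Z(\Sigma)\neq0$ and $p'=\epsilon p$ with $|\epsilon|=1$. Then $\Sigma'$ is a translate of $U_\#\Sigma$ for some $U\in\mathcal G$ with $\det U=\epsilon$.
\end{lemma}

\begin{proof}
Since $\omega_n|Z(\Sigma)|\le\M(D)$ for every filling $D$, Theorem \ref{thm:almgren} gives
\begin{equation}\label{eq:MZ}
\M(\Sigma)\ge n\omega_n|Z(\Sigma)|^\gamma .
\end{equation}
If equality holds and $Z=Z(\Sigma)\ne0$, then $\Sigma$ bounds a flat round disk of radius $|Z|^{1/n}$ on which $\Phi$ takes the value $Z/|Z|$.

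In Case I, we have $N_p(\Sigma)\ge\sqrt{1-|p|^2}\,\M(\Sigma)$, so \eqref{eq:iso} follows from \eqref{eq:MZ}. The second assertion holds because $U(n)$ acts transitively on oriented Lagrangian planes.

In Case II, write $p=|p|e^{i\theta}$. Let $L$ be the real-linear map of $V$ that fixes the hyperplane $\R^{n-1}\times e^{i\theta}\R$ and multiplies its normal by $(1-|p|^2)^{-1/2}$. If $\tau_0$ denotes the orthogonal projection of $\tau$ to this hyperplane, then $|\Phi_p(\tau)|=|p||\tau_0|$. Therefore
\[
1-|\Phi_p(\tau)|^2=(1-|p|^2)|\tau_0|^2+|\tau-\tau_0|^2=(1-|p|^2)\,|L\tau|^2 ,
\]
that is, $N_p(\Sigma)=\sqrt{1-|p|^2}\,\M(L_\#\Sigma)$. The map $L$ preserves the factor $\C$, and
\[
Z(L_\#\Sigma)=LZ,\qquad |LZ|^2=\frac{|Z|^2-(\re\bar pZ)^2}{1-|p|^2}.
\]
Applying \eqref{eq:MZ} to $L_\#\Sigma$ gives \eqref{eq:iso}. In the case of equality, the oriented disk bounded by $L_\#\Sigma$ is determined by $LZ$ up to translation. Thus $\Sigma$ is determined by $(Z,p)$ up to translation, and we may take $U=\epsilon$.
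\end{proof}

\section{Stationary integral currents}

Let $P$ and $Q$ be at distance $d>0$. After a translation, a shortest segment between them runs from $0\in P$ to $de\in Q$, where the unit vector $e$ is orthogonal to both planes. We write $\R^N=V\times\R e$ and $h(z)=\langle z,e\rangle$. On $P$ and $Q$, the variable $x$ denotes the displacement from $0$ and from $de$, respectively.

\subsection{Regularity at infinity}
We use the notion of \cite{Schoen}, as extended to cycles in \cite{Lee}.

\begin{definition}\label{def:asymptotic}
A stationary integral $n$-cycle $T$ is \emph{regular at infinity and asymptotic to $P+Q$} if the following holds. Outside a compact set, $T$ is the sum of two smooth normal graphs of multiplicity one, over exterior domains in $P$ and $Q$, with the orientations of $P$ and $Q$. Each graphing function has the form
\begin{equation}\label{eq:expansion}
u(x)=b\,|x|^{2-n}+u_1(x),\qquad |u_1|+|x||Du_1|=O(|x|^{1-n}),
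\end{equation}
where $b=b_P$ or $b_Q$ is a constant normal vector.
\end{definition}

If $\theta_1>0$, then any stationary integral cycle whose blow-downs converge to the corresponding pair of linear planes, as currents and as varifolds, satisfies this definition for some translates of the two planes. This follows from \cite{AA} and \cite[Theorem 3.3]{Lee}.

For large $R$, let $T_R$ be $T$ with the parts of the two graphs over $\{|x|>R\}$ removed, and write $\partial T_R=\Gamma_P+\Gamma_Q$. For the rest of this section, $T$ is a neck between $P$ and $Q$.

\subsection{Partial regularity}

\begin{lemma}\label{lem:reg}
The singular set of $T$ has Hausdorff dimension at most $n-3$. The regular set is connected and has multiplicity one.
\end{lemma}

\begin{proof}
By \cite[Theorem 3.1]{Lee}, a stationary integral $n$-cycle with density at most $2$ at infinity is either a cone or smooth away from a closed set of dimension at most $n-3$. If $T$ were a cone, its vertex would lie on both $P$ and $Q$. This proves the first assertion.

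We now argue as in \cite{LiWang}. Since $\mathcal H^{n-1}(\sing T)=0$, a cutoff argument shows that each component of $\reg T$ is stationary in $\R^N$. So each component is unbounded and contains an end. If the two ends belonged to different components, each component would have density $1$ at infinity. Each would then be a plane by the monotonicity formula, and $T=P+Q$. Hence $\reg T$ is connected. The multiplicity is constant on it, and equals one on the ends.
\end{proof}

\subsection{Flux and renormalized mass}
Let $\sigma=|\nabla^Th|\in[0,1]$.

\begin{lemma}\label{lem:flux}
There is a constant $F>0$ such that, for every smooth function $f$ on $\R$,
\begin{equation}\label{eq:flux}
\int f'(h)\,\sigma^2\,d\|T\|=F\,\bigl(f(d)-f(0)\bigr).
\end{equation}
The limit $\m(T)$ exists, and
\begin{equation}\label{eq:pohozaev}
n\,\m(T)=Fd .
\end{equation}
Moreover, $\sigma>0$ almost everywhere, and $0<h<d$ far out on both ends.
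\end{lemma}

\begin{proof}
Let $\eta$ be the outward unit conormal of $T_R$. By \eqref{eq:expansion}, on either boundary component
\[
\langle e,\eta\rangle=(2-n)\langle b,e\rangle R^{1-n}+O(R^{-n}),\qquad
\langle x+u,\eta\rangle=R+O(R^{3-2n}).
\]
The area element is that of the sphere of radius $R$ multiplied by $1+O(R^{2-2n})$.

Apply the first variation formula on $T_R$ to the constant field $e$, and let $R\to\infty$. This gives
\[
F:=(n-2)n\omega_n\langle b_P,e\rangle=-(n-2)n\omega_n\langle b_Q,e\rangle .
\]
The field $f(h)e$ has tangential divergence $f'(h)\sigma^2$, and in the same way it gives \eqref{eq:flux}. The position field equals $x+u$ on $\Gamma_P$ and $de+x+u$ on $\Gamma_Q$. It gives
\[
n\,\M(T_R)=2n\omega_nR^n+Fd+o(1),
\]
which is \eqref{eq:pohozaev}.

The function $h$ is real analytic on the connected manifold $\reg T$, and it is not constant because $d>0$. Hence $\sigma>0$ almost everywhere, and \eqref{eq:flux} with $f(t)=t$ shows that $F>0$. The last assertion follows from the signs of $\langle b_P,e\rangle$ and $\langle b_Q,e\rangle$.
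\end{proof}

\subsection{Calibrations}
For almost every $t\in(0,d)$, the slice $\Sigma_t=\partial(T\res\{h>t\})$ is a compactly supported integral $(n-1)$-cycle, which we regard as a cycle in $V$. At $\|\Sigma_t\|$-almost every point, $T$ is regular and $\sigma>0$. At such a point, let $\nu=\nabla^Th/\sigma$. Then
\[
\vec T=-\nu\wedge\vec\Sigma_t,\qquad \frac{\nu}{\sigma}=e+v,\qquad\text{where } v\in V,\quad |v|^2=\frac1{\sigma^2}-1 .
\]
Set $A(t)=\int\sigma^{-1}d\|\Sigma_t\|$. By the coarea formula and Lemma \ref{lem:flux},
\begin{equation}\label{eq:coarea}
\|T\|\bigl(\{t_1<h<t_2\}\bigr)=\int_{t_1}^{t_2}A\,dt,\qquad
\int\sigma\,d\|\Sigma_t\|=F\quad\text{for a.e. }t .
\end{equation}

Let $\Phi$ be a complex calibration on $V$, pulled back to $\R^N$, such that
\begin{equation}\label{eq:phases}
\Phi(\vec P)=1,\qquad \Phi(\vec Q)=-e^{i\psi}.
\end{equation}
In this subsection, $\psi$ may be any real number for which \eqref{eq:phases} holds. Put $Z(t)=Z(\Sigma_t)$. By Stokes' theorem,
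\begin{equation}\label{eq:stokes}
\omega_n\bigl(Z(t_1)-Z(t_2)\bigr)=\bigl(T\res\{t_1<h<t_2\}\bigr)(\Phi).
\end{equation}
So $Z$ extends to a locally absolutely continuous curve $(0,d)\to\C$, with
\begin{equation}\label{eq:Zprime}
\omega_nZ'(t)=\int\Phi(v\wedge\vec\Sigma_t)\,d\|\Sigma_t\| .
\end{equation}

\begin{lemma}\label{lem:ends}
We have $|Z|\to\infty$ at both ends of $(0,d)$. The direction $Z/|Z|$ tends to $1$ as $t\to0$, and to $e^{i\psi}$ as $t\to d$. For all $0<t_1<t_2<d$,
\begin{equation}\label{eq:ends}
\m(T)\ge\int_{t_1}^{t_2}A\,dt-\omega_n\re Z(t_1)-\omega_n\re\bigl(e^{-i\psi}Z(t_2)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Fix $t_2$. Up to a set of finite mass, $\{0<h<t_2\}$ is the end asymptotic to $P$. This end has infinite mass, and $\Phi(\vec T)\to1$ along it. So the behavior of $Z$ as $t\to0$ follows from \eqref{eq:stokes}. The other end is treated in the same way.

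By continuity, it suffices to prove \eqref{eq:ends} for almost all $t_1$ and $t_2$. Cutting off $u$ between the radii $R/2$ and $R$, we see that $\Gamma_P$ bounds a graph over the disk of radius $R$ with gradient $O(R^{1-n})$. The plane $\vec P$ is a maximum point of $\re\Phi$ on the Grassmannian. So the integral of $\re\Phi$ over this graph is
\[
\omega_nR^n\bigl(1+O(R^{2-2n})\bigr)=\omega_nR^n+o(1).
\]
For large $R$ we have $\partial(T_R\res\{h<t_1\})=\Gamma_P-\Sigma_{t_1}$. Since $\re\Phi$ is a calibration,
\[
\M(T_R\res\{h<t_1\})\ge\omega_nR^n-\omega_n\re Z(t_1)+o(1).
\]
Similarly, $\partial(T_R\res\{h>t_2\})=\Gamma_Q+\Sigma_{t_2}$, and the calibration $-\re(e^{-i\psi}\Phi)$ gives
\[
\M(T_R\res\{h>t_2\})\ge\omega_nR^n-\omega_n\re\bigl(e^{-i\psi}Z(t_2)\bigr)+o(1).
\]
Adding the mass between the two levels and letting $R\to\infty$ gives \eqref{eq:ends}.
\end{proof}

The next lemma replaces the calibration inequality. The parameter $p$ will be allowed to vary with the height, and $\lambda$ accounts for a rescaling of $V$.

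\begin{lemma}\label{lem:basic}
For almost every $t$, and for all $|p|\le1$ and $\lambda\ge0$,
\begin{equation}\label{eq:basic}
A(t)+\frac{\lambda^2-1}{2}\,F\ \ge\ \omega_n\re\bigl(\bar p\,Z'(t)\bigr)+\lambda N_p(\Sigma_t).
\end{equation}
If equality holds with $\lambda=1$, then $\|\Sigma_t\|$-almost everywhere
\begin{equation}\label{eq:conormal}
\nu=\Phi_p(\vec\Sigma_t)+\sqrt{1-|\Phi_p(\vec\Sigma_t)|^2}\;e .
\end{equation}
\end{lemma}

\begin{proof}
We have, pointwise,
\[
\frac1\sigma+\frac{\lambda^2-1}{2}\,\sigma\ \ge\ \sqrt{|v|^2+\lambda^2}\ \ge\
\langle\Phi_p(\vec\Sigma_t),v\rangle+\lambda\sqrt{1-|\Phi_p(\vec\Sigma_t)|^2}.
\]
Indeed, the left side is positive, and its square is $|v|^2+\lambda^2+\frac14(\lambda^2-1)^2\sigma^2$. The second step is the Cauchy--Schwarz inequality, whose equality case for $\lambda=1$ is \eqref{eq:conormal}. Now integrate over $\Sigma_t$, and use \eqref{eq:coarea} and \eqref{eq:Zprime}.
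\end{proof}

\begin{lemma}\label{lem:nonzero}
The curve $Z$ does not pass through the origin.
\end{lemma}

\begin{proof}
Suppose that $Z(t_*)=0$. Integrate \eqref{eq:basic} with $\lambda=0$, taking $p=-1$ on $(t_1,t_*)$ and $p=e^{i\psi}$ on $(t_*,t_2)$. Together with \eqref{eq:ends}, this gives $\m(T)\ge F(t_2-t_1)/2$. Letting $t_1\to0$ and $t_2\to d$, we obtain $Fd/n\ge Fd/2$. This is impossible for $n\ge3$.
\end{proof}

\begin{remark}\label{rem:minimizing}
If the pair satisfies the angle criterion, Nance's theorem \cite{Nance} provides a real constant calibration $\Phi$ on $V$ with $\Phi(\vec P)=\Phi(\vec Q)=1$. Then $Z$ is real and runs from $+\infty$ to $-\infty$, against Lemma \ref{lem:nonzero}. So necks between disjoint planes occur only for non-minimizing pairs.
\end{remark}

\section{Minimal necks}\label{sec:necks}

\subsection{Evolving ellipsoids}
Choose $a_1,\dots,a_n>0$, $c_0>0$ and $c_1,\dots,c_n\ge0$ such that
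\[
c_j^2+c_0^2a_j=K:=a_1\cdots a_n\qquad(j=1,\dots,n).
\]
For $s\ge0$, let
\[
u_j=a_j+s,\qquad \Pi=u_1\cdots u_n,\qquad W=\sqrt{\Pi-K-c_0^2s}.
\]
In this section a prime denotes $d/ds$. We have $\Pi'\ge K\sum_j a_j^{-1}\ge nc_0^2$. So $W^2$ has a simple zero at $s=0$ and is positive for $s>0$. Also,
\begin{equation}\label{eq:W}
W^2+c_j^2=\Pi-c_0^2u_j .
\end{equation}

Let $s(y)$ be the solution of $\ddot s=2(\Pi'(s)-c_0^2)$ with $s(0)=\dot s(0)=0$. Then $\dot s=\pm2W$. The solution exists for $|y|<y_*=\int_0^\infty ds/(2W)$, and $y_*$ is finite because $n\ge3$. Define
\[
\alpha_j(y)=\int_{-y_*}^y\frac{c_j}{u_j}\,dy,\qquad \zeta_j=\sqrt{u_j}\,e^{i\alpha_j},
\]
\[
M=\bigl\{\bigl(\zeta_1(y)x_1,\dots,\zeta_n(y)x_n,\ c_0(y+y_*)\bigr):|y|<y_*,\ x\in S^{n-1}\bigr\}\subset\C^n\times\R .
\]

\begin{lemma}\label{lem:model}
The set $M$ is a connected, properly embedded minimal submanifold. With a suitable orientation, it is a neck between $P=\R^n\times\{0\}$ and the plane $Q$ obtained by reversing the orientation of $\diag(e^{i\varphi_j})\R^n\times\{d\}$, where
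\begin{equation}\label{eq:modeldata}
\varphi_j=\int_0^\infty\frac{c_j\,ds}{u_jW},\qquad d=\int_0^\infty\frac{c_0\,ds}{W}.
\end{equation}
Moreover, $\m(M)=\omega_nc_0d$.
\end{lemma}

\begin{proof}
The level sets of $h$ on $M$ are ellipsoids that leave every compact set as $y\to\pm y_*$. So $M$ is connected and properly embedded.

We have $\bar\zeta_j\dot\zeta_j=\dot s/2+ic_j$. By \eqref{eq:W}, $|\dot\zeta_j|^2=\Pi/u_j-c_0^2$. Since $\im(\bar\zeta_j\dot\zeta_j)$ is constant, $\ddot\zeta_j$ is a real multiple of $\zeta_j$. Differentiating $|\dot\zeta_j|^2$ identifies the multiple:
\begin{equation}\label{eq:zeta}
\ddot\zeta_j=(\Pi/u_j)'\,\zeta_j .
\end{equation}

Let $q=\sum_kx_k^2/u_k$. The induced metric is $\Pi q\,dy^2+g_y$, where $g_y=\sum_ku_k\,dx_k^2$. The volume element of $g_y$ is $\sqrt{\Pi q}$ times the round one. Hence
\[
\Pi q\,\Delta_Mf=\partial_y^2f+\dv_{S^{n-1}}\bigl(\Pi q\,\nabla^{g_y}f\bigr).
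\]
In particular, $h$ is harmonic. Next,
\[
\Pi q\,\nabla^{g_y}x_j=\frac{\Pi}{u_j}\Bigl(q\,\partial_j-x_j\sum_k\frac{x_k}{u_k}\,\partial_k\Bigr).
\]
As a vector field on $\R^n$, the right side is tangent to every sphere about the origin. So its spherical divergence equals its Euclidean divergence, which is
\[
\frac{\Pi}{u_j}\Bigl(\frac1{u_j}-\sum_k\frac1{u_k}\Bigr)x_j=-(\Pi/u_j)'\,x_j .
\]
By \eqref{eq:zeta}, each $\zeta_jx_j$ is harmonic. Thus $M$ is minimal.

As $y\to\pm y_*$, the distance to the origin is asymptotic to $\sqrt s$. The functions $h$ and $\alpha_j$ approach their limits at the rates $s^{1-n/2}$ and $s^{-n/2}$, with the corresponding bounds on derivatives. So the ends are bounded graphs over $P$ and $Q$ with gradient $O(|x|^{1-n})$. They satisfy \eqref{eq:expansion} by \cite[Theorem 3.3]{Lee} and interior estimates. The outward direction is $-\partial_y$ on one end and $\partial_y$ on the other, which accounts for the reversed orientation of $Q$.

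Finally, $\sigma=c_0/\sqrt{\Pi q}$, so $F=n\omega_nc_0$ by \eqref{eq:coarea}. The value of $\m(M)$ follows from \eqref{eq:pohozaev}.
\end{proof}

\subsection{The two families}
A dilation of $M$ by a factor $\kappa$ corresponds to the data $\kappa^2a_j$, $\kappa^{n-1}c_0$ and $\kappa^nc_j$. So it suffices to realize each $\psi\in[0,\pi)$ for one value of $d$.

\smallskip
\noindent\textbf{Case I.} Take all $a_j=1$, all $c_j=c\in[0,1)$, and $c_0=\sqrt{1-c^2}$. Then $M$ is congruent to \eqref{eq:twisted}, and
\[
\psi=n\int_0^\infty\frac{c\,ds}{(1+s)W},\qquad \frac{W^2}{c^2}=\frac{(1+s)^n-1-s}{c^2}+s .
\]
Thus $\psi$ is continuous and strictly increasing in $c$. It vanishes at $c=0$, and as $c\to1$ it tends to
\[
n\int_0^\infty\frac{ds}{(1+s)\sqrt{(1+s)^n-1}}=\pi .
\]
Rescaling gives $C_{\psi,d}$, and \eqref{eq:mu} follows from Lemma \ref{lem:model}.

\smallskip
\noindent\textbf{Case II.} Take $a_j=1$ and $c_j=0$ for $j<n$, together with $a_n=a\in(0,1]$, $c_0^2=a$ and $c_n^2=a(1-a)$. Then $M\subset\R^{n-1}\times\C\times\R=\R^{n+2}$. Substituting $s=a\xi$ in \eqref{eq:modeldata}, we find
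\[
\psi=\varphi_n=\int_0^\infty\frac{\sqrt{1-a}\;d\xi}{(1+\xi)\sqrt{(1+a\xi)\bigl((1+a\xi)^{n-2}(1+\xi)-1\bigr)}} .
\]
This is continuous and strictly decreasing in $a$. It vanishes at $a=1$, and it tends to $\int_0^\infty(1+\xi)^{-1}\xi^{-1/2}d\xi=\pi$ as $a\to0$. Rescaling defines $E_{\psi,d}$.

\smallskip
Now let $M$ be $C_{\psi,d}$ or $E_{\psi,d}$, with its rescaled data, and write $c=c_n$. In both cases each $c_j$ is $0$ or $c$. Put $r_0=\sqrt K$. For $r\ge r_0$, define $s\ge0$ by $\Pi(s)=r^2$, and set
\[
g(r)=\frac{W(s)}{r},\qquad G(r)=\int_{r_0}^rg .
\]

\begin{lemma}\label{lem:momentum}
Let $|Z|=r\ge r_0$, and let $p=\frac Zr\bigl(\pm g(r)\pm\frac{ic}{r}\bigr)$ with any choice of signs. Then $|p|<1$ and $H(Z,p)=c_0$. Moreover,
\begin{equation}\label{eq:G}
2\bigl(G(r)-r\bigr)+c\psi\ \ge\ -(n-1)c_0d .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:W}, $1-|p|^2=c_0^2u_n/\Pi>0$. In Case I, $\Pi=u_n^n$, so
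\[
H=c_0\,u_n^{\frac{1-n}2}\,u_n^{\frac{n-1}2}=c_0 .
\]
In Case II, $\Pi=u_1^{n-1}u_n$. Since $c_1=0$, \eqref{eq:W} gives $|Z|^2-(\re\bar pZ)^2=\Pi-W^2=c_0^2u_1$. So
\[
H=\bigl(c_0^2u_1^{1-n}\bigr)^{\frac1{2n}}\bigl(c_0^2u_1\bigr)^{\frac{n-1}{2n}}=c_0 .
\]

Since $g<1$, the left side of \eqref{eq:G} is decreasing in $r$. So it is enough to compute its limit. Using $cc_j=c_j^2$, we have
\[
2G(r)=\int_0^s\sum_j\frac{W}{u_j}\,ds,\qquad c\psi=\int_0^\infty\sum_j\frac{c_j^2}{u_jW}\,ds .
\]
By \eqref{eq:W} and the identity $2WW'=\Pi'-c_0^2$, the two integrands add up to
\[
\frac{\Pi'-nc_0^2}{W}=2W'-(n-1)\frac{c_0^2}{W}.
\]
Also $r-W=(K+c_0^2s)/(r+W)\to0$, because $n\ge3$. By \eqref{eq:modeldata}, the limit is $-(n-1)c_0d$.
\end{proof}

\section{Proof of main theorems}

We prove the two theorems together. Let $T$ be a neck between $P$ and $Q$, with $0\le\psi<\pi$.

For Theorem \ref{main1}, enlarge $N$ so that $e_1,\dots,e_{2n}$ can be chosen in $V=e^\perp$. Identify their span with $\C^n$ by setting $ie_j=e_{n+j}$ for $j<n$ and $ie_n=-e_{2n}$. Then $\vec P$ is the oriented plane $\R^n$, and $-\vec Q$ is its image under $\diag(e^{i\varphi_j})$. We use Case I and put $M=C_{\psi,d}$.

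For Theorem \ref{main2}, the planes are parallel to two hyperplanes of $V\cong\R^{n+1}$. So $\varphi_j=0$ for $j<n$, and $\varphi_n=\psi$. Identify $V$ with $\R^{n-1}\times\C$ so that $\vec P$ is $\R^{n-1}\times\R$ and $-\vec Q$ is $\R^{n-1}\times e^{i\psi}\R$. We use Case II and put $M=E_{\psi,d}$. By Lemma \ref{lem:model}, $M$ is a neck between $P$ and $Q$.

In both cases \eqref{eq:phases} holds. The quantities $c_0$, $c$, $r_0$, $g$ and $G$ refer to $M$, while $A$, $F$, $\Sigma_t$ and $Z$ refer to $T$.

\subsection{The inequality}
By Lemmas \ref{lem:ends} and \ref{lem:nonzero}, $|Z|$ attains a positive minimum at some $t_*\in(0,d)$. Define
\[
\rho=\frac{|Z(t_*)|}{r_0},\qquad \lambda=\rho^{1/n}.
\]
Write $Z=|Z|e^{i\chi}$ with $\chi$ continuous. By Lemma \ref{lem:ends}, the total change $\Delta\chi$ of $\chi$ over $(0,d)$ exists and is congruent to $\psi$ modulo $2\pi$. Since $0\le\psi<\pi$,
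\begin{equation}\label{eq:winding}
|\Delta\chi|\ge\psi,\quad\text{with equality only if }\Delta\chi=\psi .
\end{equation}

Let $\delta=1$ if $\Delta\chi\ge0$, and $\delta=-1$ otherwise. We choose
\begin{equation}\label{eq:p}
p(t)=e^{i\chi(t)}\Bigl(\operatorname{sgn}(t-t_*)\,g\bigl(|Z(t)|/\rho\bigr)+i\delta\,\frac{c\rho}{|Z(t)|}\Bigr).
\end{equation}
The function $H$ is homogeneous of degree $\gamma$ in $Z$. So Lemma \ref{lem:momentum}, applied to $Z/\rho$, gives $|p|<1$ and $H(Z,p)=\rho^\gamma c_0$. Note that $\lambda\rho^\gamma=\rho$. By Lemmas \ref{lem:basic} and \ref{lem:iso},
\begin{equation}\label{eq:deficit}
\mathcal D(t):=A(t)+\frac{\lambda^2-1}{2}F-\omega_n\re(\bar pZ')-n\omega_nc_0\rho\ \ge\ 0
\end{equation}
for almost every $t$.

The term $\re(\bar pZ')$ is a total derivative on each side of $t_*$. For $t_1<t_*<t_2$, using \eqref{eq:G} we obtain
\begin{align*}
\int_{t_1}^{t_2}\re(\bar pZ')\,dt
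&=\rho\,G\bigl(|Z(t_1)|/\rho\bigr)+\rho\,G\bigl(|Z(t_2)|/\rho\bigr)+\delta c\rho\bigl(\chi(t_2)-\chi(t_1)\bigr)\\
&\ge|Z(t_1)|+|Z(t_2)|-(n-1)c_0d\rho+c\rho\bigl(\delta(\chi(t_2)-\chi(t_1))-\psi\bigr).
\end{align*}
Integrate \eqref{eq:deficit} over $(t_1,t_2)$ and insert the result in \eqref{eq:ends}. The terms $|Z(t_1)|$ and $|Z(t_2)|$ dominate the two real parts in \eqref{eq:ends}. Letting $t_1\to0$ and $t_2\to d$, we find
\[
\m(T)+\frac{\lambda^2-1}{2}Fd\ \ge\ \omega_nc_0d\,\rho+\omega_nc\rho\,\bigl(|\Delta\chi|-\psi\bigr)+\int_0^d\mathcal D\,dt .
\]
Now $Fd=n\,\m(T)$ by \eqref{eq:pohozaev}, and $\omega_nc_0d=\m(M)$ by Lemma \ref{lem:model}. Therefore
\begin{equation}\label{eq:final}
\Bigl(1+\frac n2(\lambda^2-1)\Bigr)\m(T)\ \ge\ \lambda^n\,\m(M)+\omega_nc\rho\,\bigl(|\Delta\chi|-\psi\bigr)+\int_0^d\mathcal D\,dt .
\end{equation}

By Bernoulli's inequality, $1+\frac n2(\lambda^2-1)\le\lambda^n$, with equality only for $\lambda=1$. We know that $\m(T)>0$, and that the last two terms of \eqref{eq:final} are nonnegative. Hence
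\[
\m(T)\ge\m(M).
\]

\subsection{The case of equality}
Suppose that $\m(T)=\m(M)$. Then \eqref{eq:final} forces $\lambda=\rho=1$ and $\mathcal D=0$ almost everywhere. If $c>0$, it also forces $\delta=1$, by \eqref{eq:winding}. If $c=0$, the sign $\delta$ plays no role. Thus, for almost every $t<t_*$, the pair $(\Sigma_t,p(t))$ gives equality in \eqref{eq:iso} and the conormal of $T$ satisfies \eqref{eq:conormal}, where
\begin{equation}\label{eq:pequality}
p=\frac{Z}{|Z|}\Bigl(-g(|Z|)+\frac{ic}{|Z|}\Bigr).
\end{equation}

The same argument applies with $M$ in place of $T$. Since $M$ is smooth, these conclusions hold for every slice of $M$ with $y<0$. On those slices $Z=\zeta_1\cdots\zeta_n$, so $|Z|$ takes every value in $(r_0,\infty)$.

Fix a level $t<t_*$ of $T$ as above, with $|Z(t)|>r_0$. Let $\widetilde\Sigma$ be the slice of $M$ with $y<0$ and $|Z(\widetilde\Sigma)|=|Z(t)|$. Then $Z(t)=\epsilon Z(\widetilde\Sigma)$ for some $\epsilon$ with $|\epsilon|=1$. By \eqref{eq:pequality}, the two values of $p$ differ by the same factor $\epsilon$. Lemma \ref{lem:iso} gives a rigid motion, consisting of an element $U\in\mathcal G$ with $\det U=\epsilon$ followed by a translation, that carries $\widetilde\Sigma$ to $\Sigma_t$. Let $M'$ be the image of $M$ under this motion. By \eqref{eq:equivariance} and \eqref{eq:conormal}, $M'$ and $T$ have the same conormal almost everywhere along $\Sigma_t$.

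Choose a point of $\Sigma_t$ at which $T$ is regular and $\sigma>0$. Near it, $T$ and $M'$ are real analytic minimal submanifolds that contain the same analytic $(n-1)$-dimensional submanifold and are tangent along it. By the uniqueness part of the Cauchy--Kovalevskaya theorem, they coincide near this point. The set $\reg T$ is connected by Lemma \ref{lem:reg}, and $M'$ is properly embedded. So analytic continuation gives $\reg T\subset M'$. By the constancy theorem, $T$ is the current of integration over $M'$ with multiplicity one. Hence $T$ is congruent to $M$.

Conversely, congruent necks have the same renormalized mass by \eqref{eq:pohozaev}. This completes the proof of Theorems \ref{main1} and \ref{main2}. \qed

\begin{thebibliography}{99}

\bibitem{AA} W.~K. Allard and F.~J. Almgren, Jr., \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. (2) \textbf{113} (1981), 215--265.

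\bibitem{Almgren} F.~J. Almgren, Jr., \emph{Optimal isoperimetric inequalities}, Indiana Univ. Math. J. \textbf{35} (1986), 451--547.

\bibitem{BB} J.~Bernstein and C.~Breiner, \emph{A variational characterization of the catenoid}, arXiv:1012.3941.

\bibitem{EFM} N.~Edelen, L.~A. Franco Reyna and P.~Minter, \emph{Entire area-minimizing surfaces in $\R^n$ of density two are quadratic or planar}, arXiv:2606.15795.

\bibitem{Federer} H.~Federer, \emph{Geometric measure theory}, Springer, New York, 1969.

\bibitem{HL} R.~Harvey and H.~B. Lawson, Jr., \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982), 47--157.

\bibitem{HO} D.~Hoffman and R.~Osserman, \emph{The geometry of the generalized Gauss map}, Mem. Amer. Math. Soc. \textbf{28} (1980), no.~236.

\bibitem{IJO} Y.~Imagi, D.~Joyce and J.~Oliveira dos Santos, \emph{Uniqueness results for special Lagrangians and Lagrangian mean curvature flow expanders in $\C^m$}, Duke Math. J. \textbf{165} (2016), 847--933.

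\bibitem{Joyce} D.~Joyce, \emph{Constructing special Lagrangian $m$-folds in $\C^m$ by evolving quadrics}, Math. Ann. \textbf{320} (2001), 757--797.

\bibitem{Lawlor} G.~Lawlor, \emph{The angle criterion}, Invent. Math. \textbf{95} (1989), 437--446.

\bibitem{HLee} H.~Lee, \emph{Minimal surfaces in $\R^4$ foliated by conic sections and parabolic rotations of holomorphic null curves in $\C^4$}, arXiv:1702.06047.

\bibitem{Lee} J.~Lee, \emph{Stationary integral cycles asymptotic to a pair of oriented $n$-planes in $\R^{2n}$}, arXiv:2610.37816.

\bibitem{LiWang} X.~Li and Z.~Wang, \emph{Stationary integral cycles asymptotic to a pair of transverse oriented $n$-planes at infinity}, arXiv:2611.14410.

\bibitem{Nance} D.~Nance, \emph{Sufficient conditions for a pair of $n$-planes to be area-minimizing}, Math. Ann. \textbf{279} (1987), 161--164.

\bibitem{Schoen} R.~Schoen, \emph{Uniqueness, symmetry, and embeddedness of minimal surfaces}, J. Differential Geom. \textbf{18} (1983), 791--809.

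\bibitem{Simon} L.~Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ., vol.~3, Canberra, 1983.

\bibitem{Tkachev} V.~G. Tkachev, \emph{External geometry of $p$-minimal surfaces}, arXiv:0903.0176.

\end{thebibliography}

\end{document}
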